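\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,authoryear]{natbib}
\usepackage{fullpage,times}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\out}{\mathsf{out}}
\DeclareMathOperator{\conv}{conv}
\newcommand{\head}[1]{\vspace{2mm}\noindent\textbf{#1}}

\title{Discounted Repeated Games: Equilibria, Perspective Maps\\ and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In the theory of \citet{aps}, the equilibrium payoffs of a discounted repeated game form the largest bounded fixed point of an operator on sets. Iterating the operator approximates them from outside, but does not tell us when to stop. This work settles whether any algorithm can approximate them with a guaranteed error. None can, even for two players, perfect monitoring and any fixed rational discount factor.

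We construct bimatrix games of a fixed size, with payoffs in $[-1,1]$, for which it is undecidable which of two cases holds. In the first case, both players opt out forever in every Nash equilibrium and earn zero. In the second, a subgame-perfect equilibrium pays each player at least a fixed positive constant. Players may use mixed strategies, and the result holds with or without public randomization. We also obtain a single bimatrix game whose set of rational equilibrium payoffs is undecidable. The construction rests on the perspective substitution that \citet{ghwx} used to convexify principal-agent problems. We apply it in reverse, so that linear incentive constraints carry out exact fractional-linear maps on promised payoffs.
\end{abstract}

\section{Introduction}

Repeated games are the standard model of cooperation sustained by future rewards and punishments \citep{ms}. For very patient players, the folk theorem describes which payoffs can be sustained \citep{fm}. At a given discount factor the question is harder, because each promise made today must itself be an equilibrium payoff tomorrow.

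The seminal work of \citet{aps} turned this circularity into a fixed-point characterization, together with an iteration that converges to the equilibrium payoff set. It is the basis of a long line of numerical methods \citep{jyc,as,abs}, most of which restrict the players to pure strategies. The iteration is not a contraction, however, and it comes with no error bound. For the unrestricted model, in which players may mix, the following question has to our knowledge remained open.
\begin{quote}
\emph{Given a finite stage game, a discount factor and an error tolerance, can one compute the set of equilibrium payoffs, or just the best equilibrium welfare, to within that tolerance?}
\end{quote}
We show that the answer is no. With two players and perfectly observed actions, one cannot even decide whether any cooperation is possible.

Our starting point is an idea from the principal-agent model of \citet{ghwx}. There, a mechanism plays a strategy $x$ with probability $\pi$, and the incentive constraints involve the product $\pi x$. They replace $x$ by $z=\pi x$, which makes the problem convex, and recover $x=z/\pi$ at the end. Repeated games contain the same products, between mixing probabilities and promised payoffs. We use the final division as a source of nonlinearity. Incentive constraints can hold the pair $(\pi,z)$ to a straight line, and the promise $z/\pi$ then follows a fractional-linear map of our choice. Compositions of such maps suffice to run a computer program.

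\subsection{Organization \& Contributions}

Section~\ref{sec:setup} presents the model and recalls two known positive results. Section~\ref{sec:main} contains our main result, Theorem~\ref{thm:main}, which reduces the halting problem to the existence of a nontrivial equilibrium, with a constant gap in payoffs. Its core is Theorem~\ref{thm:embed}, which embeds a branching dynamical system on a hyperbola in the Pareto frontier of a repeated game. The embedding faces three obstacles. A repeated game has no state, so every equilibrium payoff can be promised after every history. Public randomization allows promises to be averaged. Finally, a set of unintended payoffs could sustain itself through promises to its own members.

Section~\ref{sec:cons} draws the consequences. The threshold problem for subgame-perfect equilibria is $\Pi^0_1$-complete. The iteration of \citet{aps} has no computable rate of convergence, and no method of inner approximation always converges. Even for one fixed game, membership in the equilibrium payoff set can be undecidable. Two supporting lemmas are proved in full in the appendices.

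\subsection{Related Work}

\noindent\textbf{Computing Equilibrium Payoff Sets.} For pure strategies with public randomization, \citet{jyc} compute inner and outer approximations. \citet{as} show that with two players the payoff set in that model is a polygon with few vertices, and \citet{abs} treat stochastic games. Mixed strategies are studied by \citet{bs} and \citet{berg}, who characterize and construct equilibria. The approximation guarantees of \citet{bc}, and those of \citet{gm} for correlated equilibria, allow the incentive constraints to be violated slightly. Our result concerns exact equilibria, so it does not conflict with these guarantees.

\head{Complexity of Repeated Games.} With limit-average payoffs, a Nash equilibrium of a two-player repeated game can be found in polynomial time \citep{ls}. With three players and discounting, finding one is PPAD-hard \citep{myth}. \citet{nz} exhibit computable strategies that have no computable best response. In their work the computation is supplied by a given strategy. Our input is only a pair of payoff matrices.

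\head{Undecidability in Games on Graphs.} The closest earlier impossibility results concern Nash equilibria with payoff constraints in undiscounted games on graphs. \citet{uw} prove undecidability for turn-based stochastic games with many players, and \citet{bms} for concurrent games with three players. Both simulate counter machines, keeping the counters in expected payoffs and the program in the game graph. We also keep counters in payoffs, but we have two players, discounting and a single state.

\head{Techniques.} Besides the substitution of \citet{ghwx}, we use self-generation \citep{aps}, punishment by the worst equilibrium \citep{abreu}, and the prime-power encoding of counters \citep{minsky}. Placing configurations on a strictly convex curve, so that convex combinations cannot forge them, is a device used by \citet{mon19} for polyhedral program invariants; see also \citet{mon26}.

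\section{The Equilibrium Problem in Repeated Games}\label{sec:setup}

\subsection{Problem Setting}

A \emph{stage game} has two players, finite action sets $A_1,A_2$, and rational payoffs $u=(u_1,u_2)$ on $A=A_1\times A_2$. It is played in periods $t=0,1,\dots$. Players may mix. They observe all past actions, but not the probabilities with which the opponent chose them. We fix a rational discount factor $\delta\in(0,1)$. The payoff of player $i$ is the expectation of $\sum_t\delta^t u_i(a_t)$; we omit the customary factor $1-\delta$. Under \emph{public randomization}, both players also observe an independent uniform signal in $[0,1]$ at the start of each period.

This gives four solution concepts: Nash or subgame-perfect equilibrium (SPE), with or without public randomization. SPE without public randomization yields the smallest payoff set, and Nash equilibrium with public randomization yields the largest. The \emph{threshold problem} asks, given a stage game and a rational vector $v^0$, whether some equilibrium has payoff $v\ge v^0$. Inequalities between vectors are coordinatewise.

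In our games each player has an action $\out$, which pays that player $0$ whatever the opponent does. An equilibrium is \emph{trivial} if, with probability one, both players choose $\out$ in every period.

\subsection{Warm-up: Outer Approximation and the Pure-Strategy Case}

We recall two known results, which are needed only in Section~\ref{sec:cons}. For $W\subseteq\RR^2$, let $B(W)$ be the set of payoffs of mixed Nash equilibria of the one-shot games $u+\delta w$, as $w$ ranges over all maps $A\to W$. Under public randomization, replace $B(W)$ by its convex hull.

\begin{prop}[\citealp{aps}; see {\citealp[Section~7.3]{ms}}]\label{prop:aps}
Let $W_0=\conv\{u(a)/(1-\delta):a\in A\}$ and $W_{t+1}=B(W_t)$. The sets $W_t$ are compact and decreasing, and their intersection is the set of SPE payoffs.
\end{prop}

\begin{prop}[\citealp{as}]\label{prop:as}
With two players, pure strategies and public randomization, the set of SPE payoffs has at most $3|A|$ extreme points.
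\end{prop}

By Proposition~\ref{prop:as}, the pure-strategy threshold problem asks for a self-generating polygon with a bounded number of vertices. This is a first-order sentence over the reals, so it is decidable \citep{tarski}. We will see that mixing produces curved frontiers with no such finite description.

\section{The Undecidability of Equilibrium Payoffs}\label{sec:main}

A two-counter machine is a finite program with two nonnegative integer counters. Each line halts, or increments a counter and jumps, or branches on whether a counter is zero and decrements it if it is not. We fix such a machine $\cM$ for which the set of $n$ such that $\cM$ halts from counter values $(n,0)$ is $\Sigma^0_1$-complete \citep{minsky}.

\begin{theorem}[Undecidability of Cooperation]\label{thm:main}
For every rational $\delta\in(0,1)$ there are integers $d_1,d_2$, a rational $\varepsilon>0$, and an algorithm that maps each $n$ to a $d_1\times d_2$ stage game $G_n$ with payoffs in $[-1,1]$, such that the following holds in the repeated game.
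\begin{enumerate}
\item If $\cM$ halts on $n$, every Nash equilibrium is trivial, even with public randomization.
\item Otherwise, some SPE without public randomization pays each player at least $\varepsilon$.
\end{enumerate}
\end{theorem}

The proof passes through a dynamical system on the hyperbola
\[
\cH=\{w\in(0,\infty)^2: w_1w_2=1\}.
\]

\begin{definition}[Rule System]
A \emph{rule} consists of a player $i$, a \emph{window} $[\alpha,\beta]$ with $0<\alpha\le\beta$, and \emph{shifts} $\gamma_1,\dots,\gamma_k>-\alpha$, all rational. It \emph{applies} to $w\in\cH$ if $w_i\in[\alpha,\beta]$. The \emph{successors} of $w$ are then the points of $\cH$ whose $i$-th coordinates are $(w_i+\gamma_j)/\delta$, for $j=1,\dots,k$.

A \emph{rule system} is a finite set of rules. A set $T\subseteq\cH$ is \emph{self-supporting} if for each $w\in T$ some rule applies to $w$ and has all its successors in $T$. A point is \emph{viable} if it belongs to a self-supporting set.
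\end{definition}

The set of all viable points is itself self-supporting. Fix a rational $\rho$ with $1<\rho<1/\delta$. We call $(\rho^r,\rho^{-r})$, for integers $r\ne0$, the \emph{relay points}, and we reserve them for a separate purpose.

\begin{definition}[Admissibility]
Let $R\ge2$ be an integer. A rule system is \emph{$R$-admissible} if every rule satisfies the following.
\begin{itemize}
\item[(A1)] $1\le k\le3$ and $|\gamma_j|\ge1/R$ for all $j$. The window and its \emph{images} $[(\alpha+\gamma_j)/\delta,(\beta+\gamma_j)/\delta]$ lie in $[1/R,R]$.
\item[(A2)] $\sum_{j:\gamma_j<0}\beta/(\beta+\gamma_j)\ge k+1/R$.
\item[(A3)] No image contains an integer power of $\rho$, and the window contains no such power other than $1$.
\end{itemize}
\end{definition}

Note that (A1) implies $|\gamma_j|\le R$. Condition (A2) will prevent unintended payoffs from sustaining themselves. Admissible systems can simulate $\cM$, as we prove in Appendix~\ref{app:sim}.

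\begin{lemma}\label{lm:sim}
There is an integer $R$ such that, given $n$, one can compute an $R$-admissible system $\cS_n$ and a rational point $w^{(n)}\in\cH$, not a relay point, with the following properties.
\begin{enumerate}
\item The systems $\cS_n$ differ only in the value of one shift.
\item In each of these systems, $w^{(n)}$ is viable if and only if $\cM$ does not halt on $n$.
\item In $\cS_n$, the point $(1,1)$ is viable if and only if $w^{(n)}$ is viable.
\end{enumerate}
\end{lemma}

Our second theorem realizes viability in a repeated game. Given a constant $K$, the \emph{loss} of an equilibrium with payoff $v$ is the vector $(K,K)-v$.

\begin{theorem}[Embedding Theorem]\label{thm:embed}
From an $R$-admissible rule system one can compute a stage game and a rational $K\ge2$ such that:
\begin{itemize}
\item[(a)] If $(1,1)$ is viable, every viable point is the loss of an SPE without public randomization.
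\item[(b)] If a point of $\cH$ is the loss of a Nash equilibrium with public randomization, then it is viable or it is a relay point.
\item[(c)] If $(1,1)$ is not viable, every Nash equilibrium with public randomization is trivial.
\end{itemize}
The stage payoffs are bounded in absolute value by a function of $\delta,\rho,R$. The numbers of actions depend only on $\delta,\rho,R$ and on the player and the number of shifts of each rule.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:embed} to $\cS_n$. The size of the game does not depend on $n$, and its payoffs are bounded by an integer $C$ that does not depend on $n$. If $\cM$ halts on $n$, part (c) applies. Otherwise, part (a) gives an SPE with loss $(1,1)$, which pays each player $K-1\ge1$. Divide all stage payoffs by $C$ and take $\varepsilon=1/C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:embed}}

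We assemble the game from small blocks. In each block one player, the \emph{mixer}, randomizes and must be indifferent among his actions. The other player, the \emph{monitor}, has deviations whose values depend on the mixing probabilities. Within a block we write a loss vector as $(x,y)$, with the mixer's loss first.

\begin{definition}[Block]\label{def:block}
A \emph{block} consists of a choice of mixer, a finite set $J$ of \emph{branches}, rational \emph{offsets} $g_j$ for $j\in J$, a rational \emph{cap} $\bar x$, and the following rational affine functions on the simplex $\Delta(J)$: a \emph{stage loss} $h$, a finite nonempty set of \emph{tests}, and a finite set of \emph{side conditions}.

The block \emph{generates} $(x,y)$ from $W\subseteq\RR^2$ if there are $p\in\Delta(J)$ and points $(x_j,y_j)\in W$ such that
\begin{align*}
&x=g_j+\delta x_j\ \text{ for all } j\in J, && x\le\bar x,\\
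&y=h(p)+\delta\textstyle\sum_{j\in J}p_jy_j, && y\le\tau(p)\ \text{ for every test }\tau,
\end{align*}
and $f(p)\ge2$ for every side condition $f$. It \emph{weakly generates} $(x,y)$ if the same holds with two relaxations: the first equation becomes $x\ge g_j+\delta x_j$ for all $j$ with $p_j>0$, and $f(p)\ge2$ becomes $f(p)\ge1$.
\end{definition}

The next lemma turns any family of blocks into a game. Its proof is in Appendix~\ref{app:game}.

\begin{lemma}\label{lm:game}
From a finite family of blocks and a rational $K>0$, one can compute a stage game with actions $\out$ such that the following holds.
\begin{enumerate}
\item Suppose that each point of $W\subseteq[0,K]^2$ is generated from $W$ by some block. Then each point of $W$ is the loss of an SPE without public randomization.
\item Let $\Lambda$ be the closed convex hull of the losses of all Nash equilibria with public randomization. Let $\Gamma$ be the set of points that some block weakly generates from $\Lambda$. Then $\Lambda$ is nonempty and compact, and
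\begin{equation}\label{eq:hull}
\Lambda\subseteq\conv\big(\Gamma\cup\{(K,K)\}\big)+\RR^2_{\ge0}.
\end{equation}
If $\Gamma$ is empty, every Nash equilibrium with public randomization is trivial.
\end{enumerate}
The numbers of actions depend only on the mixer and the numbers of branches, tests and side conditions of each block. The payoffs are bounded in terms of $\delta$, $K$ and a bound on the data of the blocks.
\end{lemma}

\head{The Perspective Substitution.} Following \citet{ghwx}, put $z_j=p_jy_j$. The monitor's conditions in Definition~\ref{def:block} are linear in $(y,p,z)$. We will choose the tests and the stage loss so that efficient solutions lie on the line
\begin{equation}\label{eq:line}
p_j=c\,(1+\gamma_jy),\qquad z_j=c\,\delta y,
\end{equation}
for a small constant $c$. With offset $g_j=-\gamma_j$, the mixer's indifference gives $x_j=(x+\gamma_j)/\delta$. Undoing the substitution gives
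\[
y_j=\frac{z_j}{p_j}=\frac{\delta y}{1+\gamma_jy},\qquad\text{and hence}\qquad x_jy_j=\frac{xy+\gamma_jy}{1+\gamma_jy}.
\]
Thus if $(x,y)\in\cH$, the promise $(x_j,y_j)$ lies on $\cH$ too, and it is the $j$-th successor of $(x,y)$. The remaining probability goes to an extra branch, where the monitor's promised loss is a constant $a$.

\head{The Construction.} Let $c=1/(30R^4)$. Let $N$ be the least positive integer such that
\[
a:=\rho^{-N}\le\frac{c\delta}{8R^2},\qquad\text{and let}\qquad K=\frac1a+\frac R\delta .
\]
There are two kinds of blocks.

Each rule $(i,[\alpha,\beta],\gamma_1,\dots,\gamma_k)$ has a \emph{splitter}, with mixer $i$, branches $0,1,\dots,k$ and cap $\beta$. The offsets are $g_0=\alpha-\delta/a$ and $g_j=-\gamma_j$ for $j\ge1$. Define
\[
b_j(p)=\frac{p_j/c-1}{\gamma_j}\quad(1\le j\le k),\qquad
h(p)=\Big(\frac1k-c\delta^2\Big)\sum_{j=1}^kb_j(p)-\delta ap_0 .
\]
The stage loss is $h$. The tests are $b_1,\dots,b_k$ and the constant $1/\alpha$. The side conditions are
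\[
\frac{2R^2}{c\delta}\,p_j\quad(1\le j\le k),\qquad 4p_0,\qquad 4R\,h(p).
\]

For each player $i$ and each $r\in\{1,\dots,N\}$ there is a \emph{relay} $(i,r)$. It has mixer $i$, branches $0,1$, cap $\rho^{-r}$, and
\[
g_0=g_1=\rho^{-r}(1-\delta\rho),\qquad h(p)=\rho^r(1-\delta/\rho)+p_1R/\delta .
\]
Its only test is $h(p)+\delta\rho^{r-1}$, and it has no side conditions. We call $(x,y)=(\rho^{-r},\rho^r)$ its \emph{corner} and $(x,y)=(\rho^{1-r},\rho^{r-1})$ its \emph{target}. The relays form two chains that lead from $(1,1)$ to the promises needed on branch $0$ of the splitters. In this way every block depends on the point $(1,1)$.

Apply Lemma~\ref{lm:game} to these blocks. By (A1), their data are bounded in terms of $\delta,\rho,R$. This gives the claims on the size and the payoffs of the game.

\head{Viable Points Are Equilibrium Losses.} We prove (a). Let $W\subseteq[0,K]^2$ consist of all viable points and the segments
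\[
S_{i,r}=\{w: w_i=\rho^{-r},\ \rho^r\le w_{3-i}\le\rho^r+R/\delta\},\qquad i\in\{1,2\},\ 1\le r\le N.
\]
The target of relay $(i,r)$ lies in $W$: it is $(1,1)$ if $r=1$, and it belongs to $S_{i,r-1}$ otherwise. By promising the target on both branches and varying $p_1$, this relay generates all of $S_{i,r}$.

Now take a viable point $(x,y)$ and a rule that applies to it with viable successors. In the splitter of this rule, let $(x_j,y_j)$ be the $j$-th successor for $j\ge1$, and let
\[
(x_0,y_0)=\big(1/a+(x-\alpha)/\delta,\ a\big)\in S_{3-i,N}.
\]
Then $x=g_j+\delta x_j$ for all $j$, and $x\le\beta$. Choose $p_1,\dots,p_k$ as in \eqref{eq:line}. By (A1), $p_j=c\delta x_j/x\in[c\delta/R^2,cR^2]$, so the remaining probability satisfies $p_0\ge1-3cR^2\ge1/2$. We have $b_j(p)=y\le1/\alpha$, so all tests hold. Since $p_jy_j=c\delta y$ for $j\ge1$,
\[
h(p)+\delta\sum_{j=0}^kp_jy_j=(1-kc\delta^2)y-\delta ap_0+kc\delta^2y+\delta p_0a=y .
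\]
Finally, $h(p)\ge(1-3c)/R-a\ge1/(2R)$, so every side condition is at least $2$. Hence $(x,y)$ is generated from $W$, and Lemma~\ref{lm:game} gives (a).

\head{No Equilibrium Crosses the Hyperbola.} For (b) and (c), let $\Lambda$ and $\Gamma$ be as in Lemma~\ref{lm:game}. We first show that
\begin{equation}\label{eq:pos}
\Lambda\subseteq(0,\infty)^2 .
\end{equation}
Let $\mu$ be the smallest coordinate of any point of $\Lambda$. Both coordinates of every point of $\Gamma$ exceed $\delta\mu$. For a relay, this holds because its offsets and its stage loss are positive. For a splitter, the side conditions give $h(p)>0$ and $p_j>0$ for all $j$, and (A2) provides a branch with $g_j=-\gamma_j>0$. If $\mu\le0$, then $\delta\mu\ge\mu$ and $K>\mu$. By \eqref{eq:hull}, every coordinate of every point of $\Lambda$ would then exceed $\mu$, a contradiction. This proves \eqref{eq:pos}.

On the positive quadrant define the symmetric, nondecreasing function
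\[
\Phi(x,y)=\min\{xy,\ x/a,\ y/a\},\qquad\text{and let}\qquad m=\min\Big\{1,\ \min_{\Lambda}\Phi\Big\}\in(0,1].
\]
Note that $\Phi(x,y)=xy$ whenever $x,y\le1/a$. The next two lemmas show that if $m<1$, every block strictly improves the bound $\Phi\ge m$.

\begin{lemma}\label{lm:split}
Suppose that a splitter weakly generates $(x,y)$ from $\Lambda$. Then $x,y\in(0,R]$, and the following holds.
\begin{enumerate}
\item The promise on branch $0$ has $y_0<1/R$.
\item If $m<1$, then $\Phi(x,y)>m$.
\item If $m=1$, then $xy\ge1$. If moreover $xy=1$, the rule applies to $(x,y)$ and all its successors lie in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $j$ ranges over $1,\dots,k$. The side conditions give $p_j\ge c\delta/(2R^2)$, $p_0\ge1/4$ and $h(p)\ge1/(4R)$. With \eqref{eq:pos}, we obtain
\[
x+\gamma_j\ge\delta x_j>0,\qquad \frac1{4R}\le y\le\frac1\alpha\le R .
\]
Some $\gamma_j$ is negative, so $0<x\le\beta\le R$. Also $1+\gamma_jy>0$, because $\gamma_j>-\alpha$.

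Let $e_j=b_j(p)-y\ge0$ be the slack in the $j$-th test, and let $z_j=p_jy_j>0$. The equation for $y$ in Definition~\ref{def:block} becomes
\begin{equation}\label{eq:budget}
kc\delta^2y=\Big(\frac1k-c\delta^2\Big)\sum_je_j+\delta\sum_jz_j+\delta p_0(y_0-a).
\end{equation}
The first two terms on the right are nonnegative. Hence $p_0(y_0-a)\le3cR$, and $y_0\le a+12cR<1/R$. This proves the first claim.

Since $p_0(y_0-a)\ge-a$, equation \eqref{eq:budget} also gives $z_j\le3cR+a\le4cR$. Therefore $y_j=z_j/p_j\le8R^3/\delta$. By the definition of $b_j$,
\[
z_j=c(1+\gamma_jy)y_j+c\gamma_jy_je_j .
\]
Substitute this into \eqref{eq:budget}. The coefficient of $e_j$ becomes
\[
\frac1k-c\delta^2+\delta c\gamma_jy_j\ \ge\ \frac13-c-8cR^4\ >\ 0 .
\]
Dropping these terms and dividing by $c\delta$, we get
\begin{equation}\label{eq:key}
k\delta y\ \ge\ \sum_j(1+\gamma_jy)\,y_j+\frac{p_0(y_0-a)}c .
\end{equation}

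Because $\Phi\ge m$ on $\Lambda$, we have
\begin{equation}\label{eq:lower}
y_j\ge\frac m{x_j}\ge\frac{\delta m}{x+\gamma_j},\qquad p_0(y_0-a)\ge-a(1-m).
\end{equation}
Let $D=\sum_jx/(x+\gamma_j)$. All terms of $D$ are positive, and those with $\gamma_j<0$ decrease in $x$. Thus $x\le\beta$ and (A2) give $D\ge k+1/R$. Insert \eqref{eq:lower} into \eqref{eq:key}, use the identity
\[
\frac{1+\gamma_jy}{x+\gamma_j}=y+\frac{1-xy}{x+\gamma_j},
\]
and divide by $\delta y$. The result is
\begin{equation}\label{eq:contract}
m\cdot\frac{1-xy}{xy}\cdot D\ \le\ (1-m)\Big(k+\frac a{c\delta y}\Big)\ \le\ (1-m)\Big(k+\frac1{2R}\Big).
\end{equation}
If $m<1$ and $xy\le m$, the left side is at least $(1-m)(k+1/R)$, which is impossible. Since $\Phi(x,y)=xy$, the second claim follows.

If $m=1$, then \eqref{eq:contract} gives $xy\ge1$. Suppose that $xy=1$. Then $x=1/y\ge\alpha$, so the rule applies. The lower bounds \eqref{eq:lower} already make the right side of \eqref{eq:key} at least $k\delta y$, so all of them are tight. Hence $x_j=(x+\gamma_j)/\delta$ and $y_j=1/x_j$. That is, the point $(x_j,y_j)\in\Lambda$ is the $j$-th successor.
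\end{proof}

\begin{lemma}\label{lm:relay}
Suppose that a relay weakly generates $(x,y)$ from $\Lambda$. If $m<1$, then $\Phi(x,y)>m$. If $m=1$, then the relay's target lies in $\Lambda$, and $(x,y)$ is at least the relay's corner.
\end{lemma}

\begin{proof}
Merge the two promises into their $p$-weighted average, which lies in $\Lambda$ by convexity. Write it as $(\xi\rho^{1-r},\zeta\rho^{r-1})$, so that $\xi,\zeta>0$ and $\xi\zeta\ge m$. The cap forces $\xi\le1$, and the test forces $\zeta\le1$. Moreover,
\[
x\ge\rho^{-r}\big(1-\delta\rho(1-\xi)\big),\qquad y\ge\rho^{r}\big(1-(\delta/\rho)(1-\zeta)\big).
\]
Both lower bounds lie in $(0,1/a]$, so $\Phi(x,y)$ is at least their product. Since $\delta\rho<1$ and $\delta/\rho<1$, this product exceeds $\xi\zeta$ unless $\xi=\zeta=1$, in which case it equals $1$. This proves the claim for $m<1$. If $m=1$, then $\xi=\zeta=1$, which gives the other claim.
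\end{proof}

Suppose that $m<1$. The set $\{\Phi>m\}$ is convex and closed under adding nonnegative vectors. It contains $(K,K)$ and, by the two lemmas, all of $\Gamma$. By \eqref{eq:hull} it contains $\Lambda$, which contradicts the definition of $m$. Therefore $m=1$, and $w_1w_2\ge1$ on both $\Lambda$ and $\Gamma$.

\head{Equilibrium Losses on the Hyperbola.} Let $w\in\Lambda\cap\cH$. On the set of positive $w'$ with $w'_1w'_2\ge1$, the linear function $w'_1/w_1+w'_2/w_2$ has its unique minimum at $w'=w$. Since $K>1$, inclusion \eqref{eq:hull} forces $w\in\Gamma$.

If $w$ is not a relay point, Lemma~\ref{lm:relay} shows that no relay weakly generates it. So a splitter does. By Lemma~\ref{lm:split}, its rule applies to $w$ with all successors in $\Lambda\cap\cH$. By (A3), none of the successors is a relay point. Thus $\Lambda\cap\cH$ with the relay points removed is self-supporting. This proves (b).

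\head{The Collapse.} Suppose that $(1,1)$ is not viable. By the previous paragraph, $(1,1)\notin\Lambda$. We show by induction on $r$ that the target of relay $(i,r)$ is not in $\Lambda$. The case $r=1$ has just been shown. If the claim holds for $r$, then relay $(i,r)$ weakly generates nothing, by Lemma~\ref{lm:relay}. No other relay weakly generates its corner, since distinct points of $\cH$ are incomparable. No splitter does either, by (A3) and Lemma~\ref{lm:split}. So this corner is not in $\Gamma$, and hence not in $\Lambda$. It is the next target, which completes the induction.

It follows that every point of $\Gamma$ comes from a splitter. Such a point has $xy\ge1$ and $x,y\le R$, so both its coordinates are at least $1/R$. By \eqref{eq:hull}, the same is true of every point of $\Lambda$. But a splitter needs a promise in $\Lambda$ with $y_0<1/R$, by Lemma~\ref{lm:split}. Hence $\Gamma$ is empty, and Lemma~\ref{lm:game} gives (c). \qed

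\section{Notable Consequences for Equilibrium Computation}\label{sec:cons}

We first record what Theorem~\ref{thm:main} rules out for algorithms. The \emph{best welfare} is the supremum of $v_1+v_2$ over equilibrium payoffs $v$.

\begin{corollary}[Limits of Approximation]\label{cor:approx}
Fix a rational $\delta\in(0,1)$, and consider $d_1\times d_2$ games with payoffs in $[-1,1]$, where $d_1,d_2,\varepsilon$ are as in Theorem~\ref{thm:main}. The first three statements hold for each of the four solution concepts.
\begin{enumerate}
\item The threshold problem is $\Pi^0_1$-hard. For SPE it is $\Pi^0_1$-complete.
\item No algorithm approximates the best welfare with additive error less than $\varepsilon$, or within any multiplicative factor.
\item No algorithm outputs, for every game, a sequence of rational lower bounds that converges to the best welfare.
\item No computable function of the game gives a $t$ for which $W_t$ is within Hausdorff distance $\varepsilon/2$ of the set of SPE payoffs.
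\end{enumerate}
\end{corollary}

\begin{proof}
The threshold $(\varepsilon,\varepsilon)$ is met in $G_n$ exactly when $\cM$ does not halt on $n$, which gives hardness. Each $W_t$ has a computable first-order description over the reals, so one can decide whether it contains a point $v\ge v^0$ \citep{tarski}. By Proposition~\ref{prop:aps} and compactness, no SPE meets the threshold if and only if some $W_t$ contains no such point. This gives membership in $\Pi^0_1$.

The best welfare of $G_n$ is $0$ if $\cM$ halts on $n$, and at least $2\varepsilon$ otherwise. This proves the second statement. An algorithm as in the third would let us enumerate the non-halting inputs, by waiting for a positive lower bound. A function as in the fourth would let us decide halting, by testing $W_t$ against the threshold $(\varepsilon,\varepsilon)$.
\end{proof}

Table~\ref{tab} places the first statement among the known results for two players.

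\begin{table}[tbh]
\centering\footnotesize
\begin{tabular}{|c|c|c|}\hline
One-shot game, & Discounted, pure strategies, & Discounted, mixed strategies,\\
mixed strategies & with public randomization & with or without public randomization\\\hline
NP-complete & Decidable & $\Pi^0_1$-complete\\
\citep{gz} & \citep{as} & [Corollary~\ref{cor:approx}]\\\hline
\end{tabular}
\caption{The threshold problem for subgame-perfect equilibria of two-player games.}\label{tab}
\end{table}

Undecidability persists when the game is fixed and only the payoff vector varies.

\begin{corollary}[A Single Game]\label{cor:single}
For every rational $\delta\in(0,1)$ there is a bimatrix game for which it is undecidable whether a given rational vector is an equilibrium payoff, under each of the four solution concepts.
\end{corollary}

\begin{proof}
Fix an input $n_0$ on which $\cM$ does not halt, and apply Theorem~\ref{thm:embed} to $\cS_{n_0}$. The point $(1,1)$ is viable. By parts (a) and (b) and Lemma~\ref{lm:sim}, the vector $(K,K)-w^{(n)}$ is an equilibrium payoff if and only if $\cM$ does not halt on $n$.
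\end{proof}

\begin{remark}
These lower bounds extend to every model that contains ours. Examples, all with mixed strategies, are repeated games with more players, repeated games with general public monitoring, and discounted stochastic games. They also extend to two-player concurrent stochastic games with terminal rewards. To see this, stop the game after each period with probability $1-\delta$, and pay the current stage payoffs as the terminal reward.
\end{remark}

\section{Conclusion}

This paper shows that the equilibrium payoffs of two-player discounted repeated games cannot be computed, even approximately. The cause is the product of a mixing probability and a promised payoff. The perspective substitution makes this product linear, and so lets us prescribe exact dynamics on a curved Pareto frontier. Any algorithm with a general error guarantee must therefore restrict the games, restrict the strategies, or relax the incentive constraints.

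Several questions remain. Our games are large and their payoffs are finely tuned, so the result does not address small or generic games. The construction also relies on the indifference of a mixing player. It therefore does not settle pure strategies with three or more players, or correlated equilibria with a mediator who observes deviations from her recommendations.

\appendix

\section{Omitted Proof of Lemma~\ref{lm:sim}}\label{app:sim}

We first simulate $\cM$ by rescaling a single real number. We then implement each rescaling by rules on $\cH$.

\subsection{From Counters to Scalings}

Choose two distinct primes, neither equal to $1/\delta$, and let $P_1,P_2$ be their squares. The \emph{code} of the counter values $(n_1,n_2)$ is $P_1^{-n_1}P_2^{-n_2}\in(0,1]$.

The \emph{states} are the lines of $\cM$ and three checking states $V,Z_1,Z_2$. A \emph{transition} from a state $q$ has a guard $I\subseteq[0,1]$ and at most two \emph{arrows} $(q',\lambda)$. It applies to a pair $(q,s)$ with $s\in I$, and leads to the pairs $(q',\lambda s)$, one for each arrow. The transitions are listed below, with $i\in\{1,2\}$. Halting lines have none.
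\begin{center}
\begin{tabular}{|l|l|l|}\hline
State & Guard & Arrows\\\hline
increment counter $i$, go to $q'$ & $[0,1]$ & $(q',1/P_i)$\\\hline
if counter $i$ is zero, go to $q'$; & $[0,1]$ & $(q',1)$, $(Z_i,1)$\\
otherwise decrement it, go to $q''$ & $[0,1/P_i]$ & $(q'',P_i)$, $(V,P_i)$\\\hline
$V$ & $[0,1/P_i]$ & $(V,P_i)$\\\hline
$Z_i$ & $[0,1/P_{3-i}]$ & $(Z_i,P_{3-i})$\\\hline
$V$, $Z_1$, $Z_2$ & $\{1\}$ & none\\\hline
\end{tabular}
\end{center}
Call a set of pairs \emph{closed} if each of its members has an applicable transition that leads only to members. A pair \emph{survives} if it belongs to a closed set.

Let $q_0$ be the first line of $\cM$. We claim that $(q_0,P_1^{-n})$ survives if and only if $\cM$ does not halt on $n$. Suppose that the run is infinite. Take the encoded configurations of the run, the pairs $(V,s)$ for all codes $s$, and the pairs $(Z_i,s)$ for all codes $s$ with $n_i=0$. This set is closed.

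For the converse, suppose that $(V,s)$ survives and $s>0$. Each arrow from $V$ multiplies $s$ by at least $4$ and keeps it at most $1$. So the transition with guard $\{1\}$ is eventually used, and $s$ is a code. In the same way, if $(Z_i,s)$ survives and $s>0$, then $s$ is a code with $n_i=0$. Now consider a surviving pair that encodes a configuration of $\cM$. By unique factorization, it can use a zero transition only if $n_i=0$, and a decrement transition only if $n_i\ge1$. Hence the encoding of the next configuration also survives. A pair on a halting line does not survive, so the run is infinite.

\subsection{From Scalings to Rules}

Identify a point of $\cH$ with its first coordinate $t$. In rules of players $1$ and $2$, a shift $\gamma$ acts respectively as
\[
F_\gamma(t)=\frac{t+\gamma}\delta,\qquad \widetilde F_\gamma(t)=\frac1{F_\gamma(1/t)}=\frac{\delta t}{1+\gamma t}.
\]
For $\nu>0$, applying $\widetilde F_1$, then $F_{\delta(\nu-1)}$, then $\widetilde F_{-1/\nu}$ gives
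\begin{equation}\label{eq:chain}
t\ \longmapsto\ \delta-\frac\delta{1+t}\ \longmapsto\ \nu-\frac1{1+t}\ \longmapsto\ \delta\nu^2t+\delta\nu(\nu-1).
\end{equation}
All four expressions are positive and strictly increasing for $t>1/\nu$. They are pairwise distinct as rational functions, because $\delta\ne1$.

\head{Base Points.} Give the states distinct rational locations $\ell_q>1/\delta$, none a power of $\rho$. Then process the arrows one at a time. For an arrow $(q',\lambda)$ of a transition from $q$, let $\nu=\delta\sqrt\lambda$. This number is rational and different from $1$, by the choice of the primes.

Choose a rational $\theta_1\in[1/\nu+1,1/\nu+2]$, and let $\theta_2,\theta_3,\theta_4$ be its successive images in \eqref{eq:chain}. Then choose a rational $\theta_5\in[1,2]$. The \emph{chain} of the arrow consists of the six maps
\[
F_{\delta\theta_1-\ell_q},\quad \widetilde F_1,\quad F_{\delta(\nu-1)},\quad \widetilde F_{-1/\nu},\quad F_{\delta\theta_5-\theta_4},\quad F_{\delta\ell_{q'}-\theta_5},
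\]
applied in this order. They carry $\ell_q$ through $\theta_1,\dots,\theta_5$ to $\ell_{q'}$. By \eqref{eq:chain}, their composition is affine with slope $\delta\nu^2/\delta^3=\lambda$. It is therefore the map
\begin{equation}\label{eq:affine}
t\longmapsto\ell_{q'}+\lambda(t-\ell_q).
\end{equation}
We require that the six shifts be nonzero. We also require that $\theta_1,\dots,\theta_5$ differ from one another, from all points chosen earlier, and from all powers of $\rho$. These conditions exclude only finitely many values of $\theta_1$, and then only finitely many values of $\theta_5$. Call all the points $\ell_q$ and $\theta_j$ \emph{base points}.

Choose a rational $\sigma>0$, not a power of $\rho$, such that $1$ and all base points lie in $(8\sigma,1/(8\sigma))$. Choose a rational $\kappa\in(0,\sigma]$ such that $[\sigma,\sigma+\kappa]$ contains no power of $\rho$. Surround the base points by pairwise disjoint open intervals inside $(8\sigma,1/(8\sigma))$ that contain no power of $\rho$. Make each interval so short that both it and its image under $t\mapsto1/t$ have length at most $\delta\kappa$.

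By continuity, there is a rational $\eta>0$ with two properties. First, each $[\ell_q,\ell_q+\eta]$ lies in the interval around $\ell_q$. Second, for each chain starting at $\ell_q$ and each $j\le5$, the first $j$ maps carry $[\ell_q,\ell_q+\eta]$ into the interval around $\theta_j$.

\head{The Rules.} The system $\cS_n$ has four kinds of rules.
\begin{enumerate}
\item \emph{Transition rules.} A transition from $q$ with guard $I$ gives a rule of player $1$ with window $\ell_q+\eta I$. Its shifts are those of the first maps of the chains of its arrows.
\item \emph{Chain rules.} Each later map of a chain gives a rule with that map's player and shift. It applies exactly on the image of $\ell_q+\eta I$ under the preceding maps. For player $2$, the window is thus the reciprocal of this image.
\item \emph{The start rule.} This is a rule of player $1$ with window $\{1\}$ and shift $\delta t_n-1$, where $t_n=\ell_{q_0}+\eta P_1^{-n}$. Its successor is $w^{(n)}:=(t_n,1/t_n)$.
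\item \emph{Anchor rules.} Divide $[\sigma,\sigma+\kappa]$ into finitely many closed rational intervals of length at most $\delta\kappa$. Each such interval $[\alpha,\beta]$ is the window of one rule of each player, with the single shift $\delta\sigma-\alpha$.
\end{enumerate}
Finally, to every rule of the first three kinds, with window $[\alpha,\beta]$, we add the \emph{anchor shift} $\delta\sigma-\alpha$.

\head{Admissibility.} Every rule has between one and three shifts, all nonzero. Every window has length at most $\delta\kappa$, so its image under the negative shift $\gamma=\delta\sigma-\alpha$ lies in $[\sigma,\sigma+\kappa]$. In an anchor rule, $k=1$ and $\beta/(\beta+\gamma)>1$. In any other rule, the anchor shift has $\beta/(\beta+\gamma)\ge8\sigma/(2\delta\sigma)>4$. So the sum in (A2) always exceeds $k$. Condition (A3) holds by the choice of the intervals.

Only the first shift of the start rule depends on $n$. It is at least $\delta\ell_{q_0}-1>0$, and its image lies in $[\ell_{q_0},\ell_{q_0}+\eta]$. Hence one sufficiently large $R$ satisfies (A1) and (A2) for all $n$.

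\head{Correctness.} The points of $\cH$ with a coordinate in $[\sigma,\sigma+\kappa]$ form a self-supporting set. So the successor under an anchor shift is always viable.

For $s\in[0,1]$, the rules that apply at $\ell_q+\eta s$ are exactly those of the transitions that apply to $(q,s)$. At each intermediate point of a chain, the only applicable rule is the next rule of that chain. Together with \eqref{eq:affine}, this shows that the pairs $(q,s)$ for which $\ell_q+\eta s$ is viable form a closed set. Conversely, take the points $\ell_q+\eta s$ of all surviving pairs. Add the intermediate points of the transitions that witness their survival, and all points with a coordinate in $[\sigma,\sigma+\kappa]$. The resulting set is self-supporting.

Thus $\ell_q+\eta s$ is viable if and only if $(q,s)$ survives, whichever start rule is used. This gives the second property in the lemma. The third holds because only the start rule applies at $(1,1)$. \qed

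\section{Omitted Proof of Lemma~\ref{lm:game}}\label{app:game}

\subsection{The Stage Game}

Let $h_j$ and $\tau_j$ denote the values of $h$ and $\tau$ at the $j$-th vertex of $\Delta(J)$. Let $L\ge0$ be the least number such that $g_j,h_j\ge-(1-\delta)L$ in all blocks. For each side condition $f$, add to its block the test
\[
\tau_f=-L+(K+L)(f-1).
\]
We use two properties of this test. If $f(p)\ge2$, then $\tau_f(p)\ge K$. If $\tau_f(p)\ge-L$, then $f(p)\ge1$.

Besides $\out$, the players have the following actions, separately for each block. The mixer has one \emph{main action} for each branch, and one \emph{probe}. The monitor has one main action, and one probe for each test. An action of a block is \emph{matched} if the opponent plays a main action of the same block. Each player's payoff is defined as follows.
\begin{itemize}
\item A matched main action pays the mixer $(1-\delta)K-g_j$ and the monitor $(1-\delta)K-h_j$, where $j$ is the mixer's branch.
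\item The mixer's probe, if matched, pays him $K-\bar x$. The monitor's probe for the test $\tau$, if matched by branch $j$, pays her $K-\tau_j$.
\item The action $\out$ pays $0$, and an unmatched probe pays $-1$.
\item An unmatched main action pays $-1-U/(1-\delta)$, where $U\ge0$ is the largest of the payoffs above.
\end{itemize}
Every continuation payoff is at most $U/(1-\delta)$. So an unmatched main action yields a total payoff of at most $-1$, whatever follows. The profile $(\out,\out)$ is a Nash equilibrium of the stage game. The claims about the numbers of actions and the size of the payoffs are immediate.

\subsection{Proof of Part 1}

For each $w\in W$, fix a block, a distribution $p$ and promises $(x_j,y_j)\in W$ that generate $w$. Define a strategy profile with states in $W$. In state $w$, the mixer plays his main actions of this block according to $p$, and the monitor plays her main action. If the outcome is branch $j$ against the monitor's main action, the next state is $(x_j,y_j)$. After any other outcome, both players choose $\out$ forever.

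By Definition~\ref{def:block}, the bounded function $w\mapsto(K,K)-w$ satisfies the payoff recursion of this profile. Since $\delta<1$, it is the payoff function.

Consider one-shot deviations in the state $w=(x,y)$. Every main action of the block gives the mixer $K-x$, and his probe gives $K-\bar x\le K-x$. A probe of the block gives the monitor $K-\tau(p)\le K-y$. For the added tests, this holds because $\tau_f(p)\ge K\ge y$. Any other action gives a player at most $0$, while $K-x$ and $K-y$ are nonnegative. By the one-shot deviation principle, the profile is an SPE.

\subsection{Proof of Part 2}

The set $\Lambda$ contains $(K,K)$ and is bounded, so it is nonempty and compact. Fix a Nash equilibrium with public randomization. Condition on the first public signal, and let $v$ be the conditional payoff. For almost every signal, the usual properties of Nash equilibrium hold:
\begin{itemize}
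\item No deviation gives player $i$ more than $v_i$. In particular $v_i\ge0$, since $i$ can play $\out$ forever.
\item Each first action that $i$ plays with positive probability, followed by the equilibrium strategy, gives exactly $v_i$.
\item After each action profile of positive probability, play continues with a Nash equilibrium. Its loss therefore lies in $\Lambda$.
\end{itemize}
We distinguish two cases for the first period.

\head{Case 1: No Main Action Has Positive Probability.} Both stage payoffs are at most $0$. Hence $v\le\delta v'$, where $v'$ is the expected continuation payoff, and $(K,K)-v'\in\Lambda$.

\head{Case 2: Some Main Action Has Positive Probability.} Consider the block of this action. The action is matched with positive probability, since otherwise its player would get at most $-1$. So the mixer puts total probability $\pi>0$ on the main actions of this block, and the monitor puts probability $\pi'>0$ on her main action.

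Let $p$ be the mixer's distribution over branches, conditional on his playing a main action of the block. For $p_j>0$, let $(x_j,y_j)\in\Lambda$ be the continuation loss after branch $j$ meets the monitor's main action. For $p_j=0$, take any point of $\Lambda$. Define
\[
x=\max_{j:p_j>0}(g_j+\delta x_j),\qquad y=h(p)+\delta\sum_jp_jy_j .
\]
Write $v=(v_{\rm mix},v_{\rm mon})$. Each player can deviate to a probe and then play $\out$ forever. This gives the lower bounds below, for every test $\tau$. The upper bounds come from evaluating a branch that attains the maximum in $x$, and the monitor's main action:
\begin{align*}
\pi'(K-\bar x)-(1-\pi')\ &\le\ v_{\rm mix}\ \le\ \pi'(K-x)-(1-\pi'),\\
\pi(K-\tau(p))-(1-\pi)\ &\le\ v_{\rm mon}\ \le\ \pi(K-y)-(1-\pi).
\end{align*}
Hence $x\le\bar x$, and $y\le\tau(p)$ for all tests. Since $v\ge0$, the upper bounds also show that $K-x\ge0$ and $K-y\ge0$, and then that
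\begin{equation}\label{eq:dom}
v\le(K-x,\,K-y).
\end{equation}

\head{The Side Conditions.} Let $\bar v\ge0$ be the supremum of the equilibrium payoffs of the two players. Case 1 bounds each coordinate of $v$ by $\delta\bar v$. In Case 2, inequality \eqref{eq:dom} and the choice of $L$ bound it by $(1-\delta)(K+L)+\delta\bar v$. Averaging over the signal and taking the supremum gives $\bar v\le K+L$. So all coordinates in $\Lambda$ are at least $-L$.

In Case 2, it follows that $\tau_f(p)\ge y\ge-L$, and hence $f(p)\ge1$, for every side condition $f$. Therefore $(x,y)\in\Gamma$.

\head{Completing the Proof.} The set $\Gamma$ is compact. Indeed, all variables in the definition of weak generation are bounded, and all its conditions are closed; the first can be written as $p_j(x-g_j-\delta x_j)\ge0$. So the right side $C$ of \eqref{eq:hull} is closed and convex, and it is closed under adding nonnegative vectors.

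For $\lambda\in\RR^2_{\ge0}$, let $s$ and $s_C$ be the maxima of $\lambda\cdot((K,K)-w)$ over $w\in\Lambda$ and $w\in C$, respectively. Note that $s_C\ge0$. Case 1 gives $\lambda\cdot v\le\delta s$, and Case 2 gives $\lambda\cdot v\le s_C$. Averaging over the signal and taking the supremum over equilibria, we get $s\le\max\{\delta s,s_C\}$. Hence $s\le s_C$. This holds for every $\lambda\ge0$, so $\Lambda\subseteq C$ by the separating hyperplane theorem.

If $\Gamma$ is empty, Case 2 has probability zero in the first period of every equilibrium, and hence in every period. All stage payoffs are then almost surely at most $0$, and every probe pays $-1$. Equilibrium payoffs are nonnegative, so both players almost surely choose $\out$ in every period. \qed

\end{document}
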